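# Global convergence to the critical front in branching morphogenesis and other KPP systems without a comparison principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behaviour of the branching morphogenesis system of Hannezo et al. in every dimension $n$. Every solution with localized initial data and some active particles converges to the critical travelling wave, located in direction $\mathbf e$ at distance $2t-\frac{n+2}{2}\log t+s_\infty(\mathbf e)+o(1)$. In the original model, the final tissue density tends to $2$ far from the origin, whatever the data. There is no smallness or spectral assumption. The same convergence holds for the diffusive SIR model and for quadratic autocatalysis when the diffusivity ratio is less than $2$. The main tool is a Liouville theorem, proved with an entropy relative to the travelling wave.

## 1. Introduction

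We study, for $x\in\mathbb R^n$ with $n\ge1$,

$$
u_t=\Delta u+u(1-\kappa u-v),\qquad v_t=d\Delta v+u(r+\kappa u+\sigma v) \tag{1}
$$

in three cases.

| Case | $\kappa$ | $\sigma$ | $r$ | $d$ |
|---|---|---|---|---|
| (B) branching morphogenesis | $1$ | $1$ | $r\ge0$ | $0\le d\le1$ |
| (S) SIR epidemic | $0$ | $-1$ | $r>1$ | $0\le d<2$ |
| (A) autocatalysis | $0$ | $-1$ | $r=1$ | $0<d<2$ |

In (B), $u$ and $v$ are the densities of active and inactive particles. The model of Hannezo et al. [14] has $d=0$, and Kreten [17] studied $0<d<1$. In (S), $u$ is the density of infectives, $r-v$ is that of susceptibles, and $r=R_0/(R_0-1)$, so every reproduction number $R_0>1$ is covered. Case (A) is also the thermo-diffusive KPP system with Lewis number $1/d$.

### Previous results

For the scalar Fisher–KPP equation, convergence to the critical wave with a logarithmic delay is due to Bramson [6]. In $\mathbb R^n$, Gärtner [11] found the delay, and Roquejoffre, Rossi and Roussier-Michon [21] proved convergence with a direction-dependent shift. These results rely on the comparison principle, which (1) lacks.

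For (B), Kreten constructed travelling waves [16, 17] and observed numerically that compactly supported data select the critical one. In [17] he proved its stability under small perturbations, for $n=1$ and $0<d<\min\{1,2/(1+r)\}$, assuming a spectral condition that he checked numerically. He left open that condition, stability for $d=0$, boundedness of $v$, and global convergence.

Waves for (S) and (A) go back to [15] and [4]. Spreading and front-position estimates for such systems are in [7, 8]. Convergence results exist when the system reduces to a scalar equation, as (S) does for $d=0$ [9]. For related nonlocal models the front has been located up to $O(1)$ [5, 10].

Without comparison principles, Avery and Scheel [2] and Avery [1] proved selection of pulled fronts in one dimension, under spectral hypotheses and for steep data close to the front. Shu and Xiao [22] proved a global result for a multispecies competition system in which all species but one die out, so that the limit is a scalar wave.

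To my knowledge, convergence from arbitrary localized data was open for (B) with any parameters, for (S) with $d>0$, and for (A) with $d\neq1$.

### New results

The initial data are continuous and nonnegative, and satisfy

$$
u_0\not\equiv0,\qquad u_0+v_0\le Ce^{-\mu|x|}\ \text{ for some }\mu>1,\qquad v_0\le r\ \text{ in (S) and (A)}. \tag{2}
$$

Standard arguments give a unique global solution. It satisfies $u>0$ for $t>0$, $v\ge0$, $v\le r$ in (S) and (A), and $u+v\le C_Te^{-\mu|x|}$ for $t\le T$.

Let $(a,i)$ be the wave of speed $2$ from Proposition 4, normalized by $a(\xi)\sim\xi e^{-\xi}$ at $+\infty$. Put $i_-=i(-\infty)$ and

$$
k=\frac{n+2}{2},\qquad m(t)=2t-k\log t .
$$

**Theorem 1 (global convergence).** *Assume (2) and one of (B), (S), (A). The solution is bounded, and*

$$
\alpha(\mathbf e)=(4\pi)^{-n/2}\lim_{t\to\infty}\int_{\mathbb R^n}(x\cdot\mathbf e-2t)\,e^{x\cdot\mathbf e-2t}\,u(t,x)\,dx
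$$

*defines a continuous positive function on $\mathbb S^{n-1}$. Put $s_\infty=\log\alpha$. As $t\to\infty$,*

$$
\sup_{x\ne0}\big|u(t,x)-a\big(|x|-m(t)-s_\infty(x/|x|)\big)\big|\to0 .
$$

*If $d>0$, then also*

$$
\sup_{x\ne0}\big|v(t,x)-i\big(|x|-m(t)-s_\infty(x/|x|)\big)\big|\to0 .
$$

*If $d=0$, the last statement holds with the supremum over $|x|\ge R(t)$, for any $R(t)\to\infty$. Moreover, $v(t,x)$ increases to a limit $v_\infty(x)$, and $v_\infty(x)\to i_-$ as $|x|\to\infty$. In case (B) with $d=0$, we have $i_-=2$.*

Write $x=(\xi,y)\in\mathbb R\times\mathbb R^{n-1}$ and $L_d=d\Delta+2\partial_\xi$. In the frame of speed $2$, system (1) becomes

$$
u_t=L_1u+u(1-\kappa u-v),\qquad v_t=L_dv+u(r+\kappa u+\sigma v). \tag{3}
$$

**Theorem 2 (Liouville theorem).** *Let $(u,v)$ be a continuous nonnegative solution of (3) on $\mathbb R\times\mathbb R^n$, with $v\le r$ in (S) and (A). Assume that*

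1. *$u$ is bounded;*
2. *$v\le C_\lambda e^{-\lambda\xi}$ for every $\lambda<1$ sufficiently close to $1$;*
3. *$|e^\xi u-\alpha\xi|\le C$ on $\{\xi\ge0\}$, for some constant $\alpha>0$.*

*Then $(u,v)=(a,i)(\xi-\log\alpha)$.*

The same entropy proves the spectral property assumed in [17].

**Theorem 3.** *In case (B) with $n=1$ and $0<d<1$, the linearization at the critical wave has no eigenvalue with nonnegative real part in the weighted space of [17].*

The ranges of $d$ are those in which we can show that the entropy is dissipated. We make no claim for larger $d$, and none about rates of convergence.

**Sources of the method.** The function $s-1-\log s$ gives the classical Lyapunov function of Volterra and Goh [12] for constant equilibria; see also [22]. We use it relative to the wave, with a weight in the spirit of [20]. The barrier in Lemma 7 adapts the Dirichlet heat kernel idea of [13]. The moment defining $\alpha$ is an analogue of the derivative martingale [19]; see also [3].

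**Conventions.** Positive constants $c,C$ may change from line to line. Equations hold in distributions. Thus $u\in W^{2,1}_{p,\rm loc}$ for all $p<\infty$, and the same holds for $v$ if $d>0$. If $d=0$, then $v$ is $C^1$ along characteristics. This justifies the chain rule and the scalar maximum principles used below.

## 2. The travelling wave

We include a construction because [16, 17] do not cover all of (B).

**Proposition 4.** *System (3) has a bounded stationary solution $(a,i)(\xi)$ such that $a>0$, $i>0$, $i'<0$, $j:=r+\sigma i>0$, and*

$$
e^\xi a=\xi+O(1)\quad(\xi\to+\infty),\qquad i\le C_\lambda e^{-\lambda\xi}\quad(0<\lambda<1).
$$

*Its limit at $-\infty$ is $(0,i_-)$ with $i_->1$ in (B) and (S), and $(1,1)$ in (A). In (B), $\sup a<1$ and*

$$
i_-=2-d\,\frac{\int a|i'|}{\int a}. \tag{4}
$$

**Proof.** *A truncated problem.* In (B) put $h(a)=a$, $P=1$ and $\ell=8(1+r)$. Otherwise put $h(a)=(a-r)_+$, $P=r+1$ and $\ell=r$. Let

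$$
f(a,i)=a\big(1-h(a)-\min\{i,\ell\}\big),\qquad g(a,i)=a\big(r+\kappa a+\sigma\min\{i,\ell\}\big).
$$

For $0\le a\le P$ and $i\ge0$ we have $0\le g\le C_0a$. Define

$$
\mathcal Gg(\xi)=\frac12\int_\xi^\infty g(s)\,ds+\frac12\int_{-\infty}^\xi e^{2(s-\xi)/d}g(s)\,ds,
$$

omitting the second term if $d=0$. Then $L_d\mathcal Gg=-g$ and $-\frac12\sup g\le(\mathcal Gg)'\le0$.

Let $\bar a=P$ for $\xi\le1$ and $\bar a=P\xi e^{1-\xi}$ for $\xi\ge1$. Let $\bar\imath=C_0\mathcal G\bar a$, so that $\bar\imath\le C_\lambda e^{-\lambda\xi}$ for $0<\lambda<1$. Let $\underline a=P(\xi-B\sqrt\xi)e^{1-\xi}$ for $\xi\ge B^2$, and $\underline a=0$ otherwise. For large $B$ and $\xi>B^2$,

$$
L_1\underline a+\underline a=\tfrac14PB\xi^{-3/2}e^{1-\xi}\ge\underline a(\underline a+\bar\imath).
$$

So $\underline a$ is a subsolution and $\bar a$ a supersolution of $L_1a+f(a,i)=0$ whenever $0\le i\le\bar\imath$. Choose $K>0$ so that $Ka+f(a,i)$ is nondecreasing in $a\in[0,P]$. The map

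$$
(a,i)\mapsto\big((K-L_1)^{-1}(Ka+f(a,i)),\ \mathcal Gg(a,i)\big)
$$

preserves the convex set $\{\underline a\le a\le\bar a,\ 0\le i\le\bar\imath\}$. It is continuous and compact for locally uniform convergence. By Schauder's theorem it has a fixed point, and $a>0$ by uniqueness for ODEs.

The function $W=e^\xi a$ solves $W''=(h(a)+\min\{i,\ell\})W$ and vanishes at $-\infty$. It is therefore convex and increasing. As $W''$ decays exponentially at $+\infty$, a translation gives $W=\xi+O(1)$ there. Integrating the equations yields

$$
a'+2a=\int_\xi^\infty f>0,\qquad di'+2i=\int_\xi^\infty g,\qquad 2i_-=\int_{\mathbb R}g. \tag{5}
$$

We now remove the truncations and identify the limits.

*Cases (S) and (A).* If $i(\xi_0)=r$, then $g=0$ to the left of $\xi_0$, so $i'(\xi_0)=0$. Uniqueness for ODEs then gives $i=r$ on $[\xi_0,\infty)$, which is false. Hence $i<r$. Since $f\le g$, (5) gives $a'+2a\le2r$, so $a\le r$. Both truncations are inactive.

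In (S), $(r-1)a=g-f$ is integrable by (5). So $a,a'\to0$ at $-\infty$ and $\int a(1-i)=0$, which forces $i_->1$. In (A), $f=g$, so $a\to i_-$. Integrability of $g=a(1-i)$ then gives $i_-=1$.

*Case (B).* Let $U(\xi)=\int_\xi^\infty a$. Since $f+g=(1+r)a$,

$$
a'+2a+di'+2i=(1+r)U. \tag{6}
$$

We have $0<a\le1$ and $(a'+2a)'\ge-1$. Averaging over $[\xi,\xi+1]$ gives $a'+2a\le4$. Thus $i\ge2$, and so $f\le-a$, wherever $U\ge8$. Elsewhere $f\le a$. Since $\int_\xi^\infty f>0$, we get $U_-:=U(-\infty)\le16$.

It follows that $a,a'\to0$ at $-\infty$, that $\int f=0$, and that $2i_-=(1+r)U_-\le2\ell$. So the truncation is inactive. At a maximum of $a$ we have $a+i\le1$ and, by (5), $2a\le U_-$. Hence $\sup a<1$ and $(1+r)a\le i_-$.

Multiply (6) by $a$ and integrate, using $\int a(a+i)=U_-$. This gives (4). If $i_-\le1$, then $g\le(1+r)a+a^2$, so $\sup g<2$ and $|i'|<1$. Then (4) gives $i_->1$, a contradiction.

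In all cases $g>0$, so $i>0$ and $i'<0$. ∎

The next inequality gives the entropy its sign.

**Lemma 5.** *The function $\displaystyle\Lambda:=2-d-\sigma a-\frac{\kappa a^2}{2j}$ is positive on $\mathbb R$.*

**Proof.** In (S) and (A), $\Lambda\ge2-d>0$. Consider (B). The bounded function $Y=a'+a(1-a)$ satisfies

$$
Y'+(1+2a)Y=2a^2(1-a)+ai>0,
$$

so $Y>0$. With $b=2-d\ge1$, we obtain

$$
L_da=2(1-d)a'-da(1-a-i)>-ba(1-a)\ge-a(b-a).
$$

The function $\phi(s)=s^2/(2(b-s))$ is increasing and convex on $[0,b)$, and $(b-s)\phi'(s)=\phi(s)+s$. Therefore

$$
L_d\phi(a)>-a(\phi(a)+a),\qquad\text{whereas}\qquad L_dj=-a(j+a).
$$

Let $\theta$ be the largest number in $[0,1]$ with $j\ge\theta\phi(a)$ on $\mathbb R$. For $0<\theta'\le1$, the function $\psi=j-\theta'\phi(a)$ satisfies

$$
L_d\psi<a\big[(\theta'-\theta)\phi(a)-(1-\theta')a\big].
$$

If the bracket is nonpositive everywhere, then $\psi'<0$. For $d=0$ this is immediate. For $d>0$ it holds because $e^{2\xi/d}\psi'$ decreases strictly from the limit $0$ at $-\infty$. Since $\psi(+\infty)=r\ge0$, we then have $\psi>0$.

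Suppose $\theta<1$. As $\phi(a)\le Ca$, the bracket is nonpositive for some $\theta'>\theta$, which contradicts maximality. So $\theta=1$. Taking $\theta'=1$ now gives $j>\phi(a)$, which is the claim. ∎

## 3. Proof of the Liouville theorem

After a translation in $\xi$ we may assume $\alpha=1$. Put

$$
J=r+\sigma v,\qquad p=u/a,\qquad q=J/j,\qquad H(s)=s-1-\log s,
$$

$$
\eta_1=aH(p),\qquad \eta_2=jH(q),\qquad E_l=e^\xi\eta_l,\qquad W=e^\xi a,\qquad z=e^\xi(u-a).
$$

We will bound the entropy dissipation by a small multiple of a norm of $z$, and then bound that norm by the dissipation.

### Step 1. Size of the entropy

Fix an admissible $\lambda<1$ and put $\Pi(\xi)=1+\xi^2+e^{-\lambda\xi}$. We claim that

$$
-\log u\le C\Pi,\qquad-\log J\le C\Pi. \tag{7}
$$

By hypothesis 3, $u\ge c$ on some slab $L\le\xi\le L+1$ with $L>0$. Let $X_s$ be the diffusion generated by $L_1$ and started at $x$. The Feynman–Kac formula gives

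$$
u(t,x)\ge\mathbb E\Big[u(t-1,X_1)\exp\Big(-\int_0^1(\kappa u+v)(t-s,X_s)\,ds\Big)\Big].
$$

The event that $X_1$ lies in the slab has probability at least $ce^{-C\xi^2}$. Conditioned on it, the first coordinate of $X$ is a mixture of Brownian bridges whose means are at least $\min\{\xi,0\}$. So the conditional expectation of the integral is at most $C\Pi(\xi)$. Jensen's inequality gives the bound for $u$.

In (B), $J(t)\ge\int_0^1e^{sL_d}u(t-s)^2\,ds$, and Jensen's inequality gives the bound for $J$. In (S) and (A), $J\ge r/2$ on some half-space $\xi\ge L'$, and $J(t)\ge e^{-C\tau}e^{\tau L_d}J(t-\tau)$. Taking $\tau=(L'-\xi)_+/2$ proves (7).

By (7), $\eta_1\le u+Ca\Pi$ and $\eta_2\le J+Cj\Pi$. Hence $E_1$ and $E_2$ decay exponentially as $\xi\to-\infty$.

On $\{\xi\ge0\}$, the functions $z$, $J$, $p$ and $1/p$ are bounded, and $W$ is comparable to $1+\xi$. Using also $H(q)\ge(\sqrt q-1)^2$, we find

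$$
c\,\frac{z^2}{1+\xi}\le E_1\le C\,\frac{z^2}{1+\xi},\qquad E_2\ge c\,e^\xi(v-i)^2\qquad(\xi\ge0). \tag{8}
$$

Finally, $E_2$ grows more slowly than any exponential as $\xi\to+\infty$. For $r>0$ this follows from $\eta_2\le C(v-i)^2$ on $\{\xi\geq 0\}$. For $r=0$ it follows from $\eta_2\le v+Ci\Pi$, since the decay rates of $v$ and $i$ can be taken arbitrarily close to $1$. All these bounds are uniform in $(t,y)$.

### Step 2. The entropy inequality

For positive functions $F,G$ and $D\ge0$, the chain rule gives

$$
(\partial_t-L_D)\big[GH(F/G)\big]=\Big(1-\frac GF\Big)(\partial_t-L_D)F-\Big(\log\frac FG\Big)(\partial_t-L_D)G-DG\Big|\nabla\log\frac FG\Big|^2 .
$$

We have $(\partial_t-L_d)J=\sigma uJ+\kappa u^2$ and $v-i=\sigma(J-j)$. Dropping the gradient terms,

$$
\begin{aligned}
(\partial_t-L_1)\eta_1&\le(1-\kappa a-i)\eta_1-\kappa(u-a)^2-\sigma(u-a)(J-j),\\
(\partial_t-L_d)\eta_2&\le\sigma a\eta_2+\sigma(u-a)(J-j)+\kappa a^2\big(p^2-p^2/q-\log q\big).
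\end{aligned}
$$

The mixed terms cancel in the sum. The terms containing $\kappa$ combine through the identity

$$
-H(p)-(p-1)^2+p^2-\frac{p^2}{q}-\log q=\frac12H(q)-\frac12\Gamma,\qquad \Gamma:=H\Big(\frac{p^2}{q}\Big)+\frac{(p-q)^2}{q}\ge0 .
$$

Multiplying the sum by $e^\xi$ gives

$$
(\partial_t-\Delta)E_1+\big(\partial_t-d\Delta-2(1-d)\partial_\xi\big)E_2\le-iE_1-\Lambda E_2-\frac\kappa2e^\xi a^2\Gamma. \tag{9}
$$

The right side is at most $-iE_1-c_0E_2$ for some $c_0>0$. In (S) and (A) we can take $c_0=2-d$.

In (B), $\Lambda$ has a positive lower bound on every left half-line, by Lemma 5 and $\Lambda(-\infty)=2-d$. For large $\xi$ we have $a\le\frac12$ and $p\in[\frac12,2]$. For such $p$, $\Gamma\ge c_1H(q)$ with some $c_1\in(0,1]$. Indeed, $\Gamma$ vanishes only at $(1,1)$, where its Hessian is positive definite, and it is comparable to $q+1/q$ as $q\to0$ or $q\to\infty$. So for large $\xi$,

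$$
\Lambda E_2+\tfrac12e^\xi a^2\Gamma\ge c_1\Big(\Lambda+\frac{a^2}{2j}\Big)E_2=c_1(2-d-a)E_2\ge\frac{c_1}2E_2 .
$$

### Step 3. The dissipation is small compared with $z$

For small $\varepsilon>0$ put

$$
\chi(\xi)=\frac1{1+e^{\varepsilon\xi}},\qquad\omega(t,y)=\exp\big(-\varepsilon^2\sqrt{1+t^2+|y|^2}\big).
$$

Write $\langle F\rangle$ for the convolution of $F$ with $\omega$ in the variables $(t,y)$, and define

$$
\Theta=\sup_{t,\,y,\,\xi\ge0}\frac{\langle z^2\rangle}{1+\xi}<\infty .
$$

From now on the constants do not depend on $\varepsilon$.

Test (9) against $\Phi=\chi(\xi)\,\omega(t_1-t,y_1-y)$. This is allowed by Step 1. We have $|\Phi_t|+|\Delta\Phi|\le C\varepsilon^2\Phi$ and $|\Phi_\xi|\le\varepsilon\Phi$, and no first-order space derivative acts on $E_1$. So at every $(t_1,y_1)$,

$$
\int_{\mathbb R}\chi\langle iE_1+c_0E_2\rangle\,d\xi\le C\varepsilon^2\int_{\mathbb R}\chi\langle E_1\rangle\,d\xi+C\varepsilon\int_{\mathbb R}\chi\langle E_2\rangle\,d\xi .
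$$

For small $\varepsilon$ the last term is absorbed on the left. So is the part $\xi<0$ of the first term on the right, since $i\ge i(0)>0$ there. By (8) and $\int_0^\infty\chi\le1/\varepsilon$,

$$
\int_{\mathbb R}\chi\langle iE_1+E_2\rangle\,d\xi\le C\varepsilon\Theta. \tag{10}
$$

Using (8) again,

$$
\int_0^1\langle z^2\rangle\,d\xi+\int_0^\infty e^{\xi/2}\langle(v-i)^2\rangle\,d\xi\le C\varepsilon\Theta. \tag{11}
$$

### Step 4. The dissipation controls $z$

The function $z$ solves

$$
z_t-\Delta z=-(\kappa u+\kappa a+v)z-W(v-i).
$$

Take a smooth $\vartheta(\xi)\in[0,1]$ that equals $0$ for $\xi\le0$ and $1$ for $\xi\ge1$. By Young's inequality, on $\{\xi>0\}$,

$$
(\partial_t-\Delta)(\vartheta^2z^2)\le Cz^2\mathbf 1_{[0,1]}+2W|z||v-i|\le\mathcal R,
$$

where

$$
\mathcal R=Cz^2\mathbf 1_{[0,1]}+\frac{\sqrt\varepsilon\,z^2}{(1+\xi)^4}+\frac C{\sqrt\varepsilon}(1+\xi)^6(v-i)^2 .
$$

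By (11) and the definition of $\Theta$, at every $(t,y)$,

$$
\int_0^\infty(1+\xi)\langle\mathcal R\rangle\,d\xi\le C\sqrt\varepsilon\,\Theta.
$$

The function $\vartheta^2z^2$ is bounded and vanishes at $\xi=0$. Apply Duhamel's formula in the half-space and send the initial time to $-\infty$. The initial term tends to zero. The Dirichlet heat kernel is a probability density in $y$ times the half-line kernel

$$
G_\tau(\xi,\xi')\le\frac C{\sqrt\tau}\min\Big\{1,\frac{\xi\xi'}\tau\Big\}\le\frac{C(1+\xi)(1+\xi')}{\sqrt\tau\,(1+\tau)} .
$$

This bound is integrable over $\tau\in(0,\infty)$. Convolving with $\omega$, we obtain $\langle z^2\rangle\le C\sqrt\varepsilon\,\Theta\,(1+\xi)$ for $\xi\ge1$.

To cover $0\le\xi\le1$, repeat the argument in the half-space $\{\xi>-1\}$, with the cutoff $\vartheta(\xi+1)$ and with $2+\xi$ in place of $1+\xi$. This is legitimate because (7) gives the analogue of (8) on $[-1,0]$. Hence (10) also bounds $\int_{-1}^0\langle z^2+(v-i)^2\rangle\,d\xi$ by $C\varepsilon\Theta$.

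Altogether $\Theta\le C\sqrt\varepsilon\,\Theta$, so $\Theta=0$ for small $\varepsilon$. By (10), $E_1=E_2=0$ everywhere. ∎

## 4. The leading edge

We return to the Cauchy problem (1), (2). In Sections 4 and 5,

$$
\xi=|x|-m(t),\qquad N=\kappa u+v .
$$

**Lemma 6.** *The function $u$ is bounded. In (B), $\limsup_{t\to\infty}\|u(t)\|_\infty\le1$.*

**Proof.** In (B), compare with the logistic ODE.

In (S), the smoothed functions $\tilde u=e^\Delta u$ and $\tilde v=e^\Delta v$ satisfy

$$
(\partial_t-\Delta+r-1)(\tilde u-\tilde v)=(1-d)\Delta\tilde v-(r-1)\tilde v .
$$

The right side is bounded because $0\le v\le r$. As $r>1$, $\tilde u$ is bounded. Finally, $u(t+1)\le e\,\tilde u(t)$.

In (A) we use the theorem of La, Roquejoffre and Ryzhik [18], in the case of a linear reaction rate. It states that for $d>0$, solutions of $S_t=d\Delta S-uS$, $u_t=\Delta u+uS$ on $\mathbb R^n$ with bounded nonnegative data are bounded uniformly in time. Take $S=1-v$. ∎

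**Lemma 7.** *There is $t_0\ge2$ such that, for $t\ge t_0$, we have $m(t)\ge t$, $m'(t)\ge1$ and*

$$
u\le C\Big(\frac t{|x|}\Big)^{\frac{n-1}2}\frac{1+\xi}{(1+\xi^2/t)^2}\,e^{-\xi}\qquad(\xi\ge0). \tag{12}
$$

*Moreover, for every $\lambda<1$ sufficiently close to $1$,*

$$
u+v\le C_\lambda e^{-\lambda\xi}\qquad(t\ge t_0,\ x\in\mathbb R^n). \tag{13}
$$

**Proof.** Let $\bar u=(t/|x|)^{(n-1)/2}e^{-\xi}\Phi(t,\xi)$ with $\Phi\ge0$. A direct computation shows that $\bar u_t\ge\Delta\bar u+\bar u$ in $\{|x|\ge t\}$ provided

$$
\mathcal P\Phi:=\Phi_t-\Phi_{\xi\xi}+\frac kt\Phi_\xi-\Big(\frac3{2t}+\frac1{t^2}\Big)\Phi\ge0 .
$$

With $s=\xi/\sqrt t$ and $h(s)=(1+s^2)^{-2}$, take

$$
\Phi=(1-Kt^{-1/2})\,\xi e^{-\xi^2/4t}+h(s).
$$

Then

$$
t\,\mathcal P\Phi=Q(s)+\frac K2se^{-s^2/4}+O_K(t^{-1/2})\,h(s),
$$

$$
Q(s)=-h''-\frac s2h'-\frac32h+k\Big(1-\frac{s^2}2\Big)e^{-s^2/4}.
$$

Here $Q(0)=\frac52+k>0$ and $Q/h\to\frac12$ as $s\to\infty$. For large $K$, the first two terms in $t\,\mathcal P\Phi$ therefore sum to at least $ch$ on $[0,\infty)$. For $t\ge t_0$ with $t_0$ large, we get $\mathcal P\Phi\ge0$ and $\Phi\ge h$ on $\{\xi\ge0\}$.

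A multiple of $\bar u$ dominates $u$ on $\{\xi=0\}$, by Lemma 6, and at $t=t_0$, since $\mu>1$. As $u_t\le\Delta u+u$, (12) follows. This also gives (13) for $u$.

For a unit vector $\mathbf e$, put $\Psi=e^{-\lambda(x\cdot\mathbf e-m(t))}$. Then $u\le C\Psi$ and $(\partial_t-d\Delta)\Psi=(\lambda m'-d\lambda^2)\Psi$. We use the following scalar inequalities.

* In (S) and (A): $(\partial_t-d\Delta)v\le ru$, and $2\lambda-d\lambda^2>0$.
* In (B) with $d=1$: $(\partial_t-\Delta)(u+v)=(1+r)u$, and $2\lambda-\lambda^2>0$.
* In (B) with $d<1$: $(\partial_t-d\Delta-u)v\le Cu$, and $2\lambda-d\lambda^2>1\ge\limsup\|u(t)\|_\infty$ for $\lambda$ near $1$.

In each case a large multiple of $\Psi$ is a supersolution for large times. So $v\le C_\lambda\Psi$, with $C_\lambda$ independent of $\mathbf e$. Choosing $\mathbf e$ with $x\cdot\mathbf e=|x|$ gives (13). ∎

**Proposition 8.** *The limit $\alpha(\mathbf e)$ in Theorem 1 exists and is continuous and positive. There is $C_*$ such that, for every $L>0$,*

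$$
\limsup_{t\to\infty}\ \sup_{\mathbf e,\ 0\le b\le L}\big|e^{b}\,u\big(t,(m(t)+b)\mathbf e\big)-\alpha(\mathbf e)\,b\big|\le C_* .
$$

The point is that $C_*$ does not depend on $L$.

**Proof.** All estimates below are uniform in $\mathbf e$. Write $x=(2t+\rho)\mathbf e+y$ with $y\perp\mathbf e$. In the coordinates $(t,\rho,y)$, the function $w=e^\rho u$ solves

$$
w_t=\Delta w-F,\qquad F=Nw .
$$

*The source is localized.* Put $\zeta=x\cdot\mathbf e-m(t)=\rho+k\log t$ and $D=|x|-x\cdot\mathbf e\ge0$. Then $\xi=\zeta+D$ and $w=t^{-k}e^\zeta u$. Since $|y|^2\le2D|x|\le2D(2t+|\xi|)$,

$$
|\zeta|+|y|/\sqrt t\le1+2(D+|\xi|).
$$

Fix an admissible $\lambda\ge\frac23$. Lemma 6 and (13) give $e^\xi Nu\le Ce^{-(1-\lambda)|\xi|}$, so $F\le Ct^{-k}e^{-D-(1-\lambda)|\xi|}$. They also give $u\le Ce^{-\xi/2}$, so $w\le Ct^{-k}e^{-(|\zeta|+D)/2}$ where $\zeta\le0$. Hence, with $\zeta_-=\max\{-\zeta,0\}$ and some $\nu>0$,

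$$
F+\zeta_-w\le Ct^{-k}e^{-\nu|\zeta|-\nu|y|/\sqrt t},\qquad\int_{\mathbb R^n}(F+\zeta_-w)\le Ct^{-3/2}. \tag{14}
$$

*Moments.* Let $M(t)=\int w$ and $Z(t)=\int\rho w$. By (14),

$$
Z'=-\int\rho F=O(t^{-3/2}\log t).
$$

So $Z$ converges uniformly in $\mathbf e$, and its limit $(4\pi)^{n/2}\alpha(\mathbf e)$ is continuous. From (12), Lemma 6 and $\int_{|x|=R}e^{x\cdot\mathbf e}\,dS\le CR^{(n-1)/2}e^R$,

$$
M(t)\le Ct^{-3/2}\Big(1+\int_0^\infty\frac{1+\xi}{(1+\xi^2/t)^2}\,d\xi\Big)\le Ct^{-1/2}. \tag{15}
$$

*Positivity.* Where $\zeta\ge0$ we have $N\le C_1e^{-\zeta/2}$. Let $\psi=0$ for $\zeta\le0$. For $\zeta>0$, let $\psi''=C_1e^{-\zeta/2}\psi$ with $\psi(0)=0$ and $\psi'(0^+)=1$. Then $\psi$ is convex and nondecreasing, and $\psi\le C\zeta_+$ by Gronwall's inequality. Viewing $\psi''$ as a measure,

$$
\frac d{dt}\int\psi(\zeta)w=\int\Big(\psi''+\frac kt\psi'-N\psi\Big)w\ge0 .
$$

Therefore

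$$
0<c\le\int\zeta_+w=Z+kM\log t+\int\zeta_-w .
$$

The last two terms tend to zero by (14) and (15). So $\alpha(\mathbf e)>0$.

*Pointwise asymptotics.* Fix a large time $t$ and $b\in[0,L]$. We compare $w(t)$ at the two points $P_\pm=(-k\log t\pm b,\,0)$. They satisfy

$$
t^kw(t,P_+)=e^bu\big(t,(m(t)+b)\mathbf e\big),\qquad0\le t^kw(t,P_-)\le\sup u .
$$

Put $\hat\rho=\rho+k\log t$, with this fixed $t$. By Duhamel's formula,

$$
w(t,P_+)-w(t,P_-)=\int K_{t-t_0}\,w(t_0)-\int_{t_0}^t\!\int K_{t-s}\,F(s)\,ds,
$$

$$
K_\tau=(4\pi\tau)^{-n/2}\operatorname{sgn}(\hat\rho)\,e^{-(|y|^2+(b-|\hat\rho|)^2)/4\tau}\big(1-e^{-b|\hat\rho|/\tau}\big).
$$

For $s\le t/2$, uniformly in $(\rho,y)$,

$$
t^kK_{t-s}=(4\pi)^{-n/2}b\hat\rho+O\Big(b|\hat\rho|\,\frac{s+b^2+\hat\rho^2+|y|^2}t\Big).
$$

By (14) and the exponential decay of $w(t_0)$, the error contributes $O_L(t^{-1/2}\log^3t)$. After multiplication by $t^k$, the initial term and the times $s\le t/2$ thus give

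$$
(4\pi)^{-n/2}\,b\,\big[Z(t/2)+kM(t/2)\log t\big]+o(1)=\alpha(\mathbf e)b+o(1).
$$

For $t/2\le s\le t$, (14) gives $t^kF(s)\le Ce^{-\nu|\hat\rho|}$. Also $\int_0^\infty\!\int|K_\tau|\,dy\,d\tau=\min\{b,|\hat\rho|\}$, the Green function of the half-line. These times contribute at most $C\int|\hat\rho|e^{-\nu|\hat\rho|}\,d\hat\rho$, which is independent of $b$ and $L$. ∎

## 5. Proof of Theorem 1

### The front

Take $t_l\to\infty$ and $\mathbf e_l\to\mathbf e$, and consider

$$
(u_l,v_l)(t,x)=(u,v)\big(t_l+t,\ (m(t_l)+2t)\mathbf e_l+x\big).
$$

These functions are locally uniformly bounded by (13). By parabolic estimates, a subsequence of $u_l$ converges locally uniformly. If $d>0$, the same holds for $v_l$.

If $d=0$, then at each fixed $x$,

$$
v(t)=v(t-T)\,e^{\sigma\int_{t-T}^tu}+\int_{t-T}^tu(s)\big(r+\kappa u(s)\big)e^{\sigma\int_s^tu}\,ds .
$$

On $\{\xi\ge-L\}$ the first term is at most $C_Le^{-\lambda T}$ when $t-T\ge t_0$, by (13). So locally uniform convergence of $u_l$ implies that of $v_l$.

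At the point where $(u_l,v_l)(t,x)$ is evaluated, $\xi$ tends to $x\cdot\mathbf e$ and the direction tends to $\mathbf e$. After a rotation the limit solves (3). By Lemmas 6 and 7 and Proposition 8, it satisfies the hypotheses of Theorem 2 with $\alpha=\alpha(\mathbf e)$. So it equals $(a,i)(x\cdot\mathbf e-s_\infty(\mathbf e))$.

The sequences were arbitrary, and (13) controls large $\xi$. Hence, for every $L$,

$$
\sup_{\xi\ge-L}\big|(u,v)(t,x)-(a,i)\big(\xi-s_\infty(x/|x|)\big)\big|\to0. \tag{16}
$$

It remains to treat the balls $\Omega_L(t)=\{\xi\le-L\}$. We use the barrier

$$
\mathcal E=\exp\Big(\gamma\big(\sqrt{1+|x|^2}-m(t)\big)\Big),\qquad0<\gamma\le1 .
$$

It is comparable to $e^{\gamma\xi}$. For $0\le D\le2$ and $t\ge t_0$,

$$
-C\gamma\mathcal E\le(\partial_t-D\Delta)\mathcal E\le-\gamma\mathcal E. \tag{17}
$$

### The wake when $d>0$

In (B) and (S), put $(X,Y)=(v,u)$, $X_c=1$ and $X_-=i_-$. In (A), put $(X,Y)=(u,1-v)$, $X_c=0$ and $X_-=1$. Then $X_->X_c$, and $Y$ is bounded and nonnegative. With the corresponding diffusivities $D_X,D_Y>0$,

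$$
0\le(\partial_t-D_X\Delta)X\le CY(1+X),\qquad(\partial_t-D_Y\Delta)Y\le-(X-X_c)Y .
$$

We must show that $(X,Y)$ is close to $(X_-,0)$ in $\Omega_L(t)$ for large $L$ and $t$.

Let $\delta>0$. By (16), for every large $L$ there is $T$ such that $|X-X_-|\le\delta$ on $\partial\Omega_L(t)$ for $t\ge T$. The maximum principle gives

$$
X\ge X_--\delta-X_-\,e^{(t-T)D_X\Delta}\mathbf 1_{\Omega_L(T)}\qquad\text{in }\Omega_L(t). \tag{18}
$$

The last term tends to zero uniformly. In particular, there are $\beta>0$ and $L_0$ such that $X\ge X_c+\beta$ in $\Omega_{L_0}(t)$ for large $t$. Fix $\gamma$ small compared with $\beta$. Then (17) gives $Y\le C\mathcal E$ in this region, and so

$$
(\partial_t-D_X\Delta)(1+X)\le C_2\,\mathcal E\,(1+X).
$$

By (17), $B(1-C_2\mathcal E/\gamma)$ is a supersolution for every $B>0$. It is at least $B/2$ in $\Omega_L(t)$ when $L$ is large. Taking $B$ large shows that $X$ is bounded.

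Consequently $X+C\mathcal E$ is a subsolution of the heat equation in $\Omega_{L_0}(t)$, for a suitable $C$. Arguing as in (18),

$$
\limsup_{t\to\infty}\ \sup_{\Omega_L(t)}\big(|X-X_-|+Y\big)\le\delta+Ce^{-\gamma L}.
$$

Since $\delta$ is arbitrary and $L$ may be taken arbitrarily large, this and (16) prove the theorem for $d>0$.

### The wake when $d=0$

Now $v$ is nondecreasing in time. By (16) and $i_->1$, there are $\beta,L_0,R>0$ such that $v\ge1+\beta$ in $\Omega_{L_0}(t)\setminus B_R$. So for large $t$,

$$
(\partial_t-\Delta+\beta)u\le(1+\beta)\,u\,\mathbf 1_{B_R}\qquad\text{in }\Omega_{L_0}(t). \tag{19}
$$

We claim that $V(t,x)=\int_1^tu(s,x)\,ds$ is bounded on $B_R$, uniformly in $t$.

In (S), $(u-v)_t=\Delta u-(r-1)u$. Thus $\Delta V-(r-1)V$ is bounded, and the maximum principle bounds $V$.

In (B), $(u+v)_t=\Delta u+(1+r)u$ and $v(t)\ge v(1)e^V$, where $v(1)$ is continuous and positive. Hence on $B_{R+1}$,

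$$
\Delta V\ge ce^V-(1+r)V-C\ge V^2-C' .
$$

Comparison with a large multiple of the Keller–Osserman barrier $((R+1)^2-|x|^2)^{-2}$ proves the claim.

Let $u_*$ solve $(\partial_t-\Delta+\beta)u_*=(1+\beta)u\mathbf 1_{B_R}$ on $\mathbb R^n$ with zero initial data. The source is bounded and integrable in space-time, so $\|u_*(t)\|_\infty\to0$. Moreover,

$$
\int_0^\infty u_*\,dt=(1+\beta)(\beta-\Delta)^{-1}\Big(\mathbf 1_{B_R}\int_0^\infty u\,dt\Big)
$$

is bounded and tends to zero as $|x|\to\infty$. For small $\gamma$, (17) and (19) give $u\le C\mathcal E+u_*$ in $\Omega_{L_0}(t)$. Together with (16), this proves the convergence of $u$.

The same bound and (13) show that $\int_0^\infty u\,dt$ is bounded uniformly in $x$. Since $0\le v_t\le Cu(1+v)$, the function $v$ is bounded and increases to a limit $v_\infty$.

Finally, let $L\ge L_0$, and for large $|x|$ define $t_x$ by $m(t_x)=|x|+L$. For $t\ge t_x$,

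$$
0\le v(t,x)-v(t_x,x)\le C\int_{t_x}^\infty u(s,x)\,ds\le Ce^{-\gamma L}+o(1)\qquad(|x|\to\infty).
$$

By (16), $v(t_x,x)=i(-L-s_\infty(x/|x|))+o(1)$. Letting $|x|\to\infty$ and then $L\to\infty$ gives the statements about $v$. In (B), $i_-=2$ by (4). ∎

## 6. Proof of Theorem 3

We first check that the critical front of [17] is our wave. Let $(\tilde a,\tilde\imath)$ be any bounded nonnegative wave of speed $2$ that vanishes at $+\infty$, with $\tilde a\not\equiv0$. The function $\widetilde W=e^\xi\tilde a$ solves $\widetilde W''=(\tilde a+\tilde\imath)\widetilde W$, so it is convex, increasing and of subexponential growth. Hence $\tilde a$ and $\tilde\imath=\mathcal G[\tilde a(r+\tilde a+\tilde\imath)]$ are $O(e^{-\lambda\xi})$ for all $\lambda\in(0,1)$. It follows that $\widetilde W=\alpha\xi+O(1)$ at $+\infty$, with $\alpha>0$. By Theorem 2, $(\tilde a,\tilde\imath)$ is a translate of $(a,i)$.

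The weight in [17] is a smooth positive function $\varpi$, equal to $e^{-\xi}$ for $\xi\ge1$ and to $e^{-\alpha_-\xi}$ for $\xi\le-1$, where $0<\alpha_-<1$. Suppose that $\operatorname{Re}\nu\ge0$, that $\varphi/\varpi,\ \psi/\varpi\in H^2(\mathbb R)$, and that

$$
\nu\varphi=L_1\varphi+(1-2a-i)\varphi-a\psi,\qquad\nu\psi=L_d\psi+(2a+j)\varphi+a\psi .
$$

Put $Q_1=e^\xi|\varphi|^2/a$ and $Q_2=e^\xi|\psi|^2/j$. The computation leading to (9), taken to second order at $p=q=1$, gives

$$
2\operatorname{Re}\nu\,(Q_1+Q_2)-Q_1''-dQ_2''-2(1-d)Q_2'\le-iQ_1-\Lambda Q_2. \tag{20}
$$

We show that $Q_1$ and $Q_2$ are integrable.

At $-\infty$, the limiting ODE system has exponents $-1\pm\sqrt{i_-+\nu}$ and $(-1\pm\sqrt{1+d\nu})/d$. Each has real part either at least $0$ or at most $-2$, and the weight excludes the second kind. By roughness of exponential dichotomies, $\varphi,\psi=O(e^{\epsilon|\xi|})$ for every $\epsilon>0$.

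The function $W'/W$ is a global solution of $Y'=a+i-Y^2$, and $a+i\le3$. So $W'/W\le\sqrt3$, and $a\ge ce^{(\sqrt3-1)\xi}$ for $\xi\le0$. Thus $Q_1$ and $Q_2$ decay exponentially at $-\infty$.

At $+\infty$, $Q_1\le C|e^\xi\varphi|^2$ is integrable, and so is $Q_2$ if $r>0$. If $r=0$, then $(\nu-L_d)\psi=O(e^{-(2-\epsilon)\xi})$ and $\psi=O(e^{-\xi})$. The same splitting of exponents gives $\psi=O(e^{-(2-\epsilon)\xi})$. Since $j\ge a^2/4$ by Lemma 5, $Q_2$ is again integrable.

Testing (20) against cutoffs that tend to $1$ gives $\int(iQ_1+\Lambda Q_2)\le0$. By Lemma 5, $\varphi=\psi=0$. ∎
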